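\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\def\P{\mathbb{P}}
\def\hP{\widehat{\mathbb{P}}}
\def\Pr{\mathbf{P}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\one{\mathbf{1}}
\def\ob{\mathcal{O}}
\def\emp{\mathcal{E}}
\def\DD{\mathcal{D}}
\def\Cinf{\mathcal{C}_\infty}
\def\sam{\mathcal{S}}
\def\nn{\mathbf{n}}
\def\ee{\mathbf{e}}
\def\bb{\mathfrak{b}}
\def\err{\mathrm{err}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Location of the localization ball and extreme eigenvalues\\ for random walks among random obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Each vertex of $\Z^d$, $d\ge2$, independently carries an obstacle with probability $1-p$, and a simple random walk is killed at the first obstacle it meets. For supercritical $p$, Ding and Xu showed that the walk conditioned to survive until time $n$ is, at each time after $Cn(\log n)^{-2/d}$, very likely to be in a ball of volume about $d\log_{1/p}n$ determined by the environment. We find the optimal range of times: localization holds on $[t_n,n]$ if and only if $t_n\gg n(\log n)^{-1-2/d}$. On this scale we identify the limit law of the center of the ball and the fluctuations of the logarithm of the survival probability, and we prove aging. These results follow from Poisson statistics for the lowest Dirichlet eigenvalues of a large box, which we prove for every $p\in(0,1)$. The main step is a ratio limit theorem for the Lifshitz tail at the scale of the effect of a single obstacle.
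\end{abstract}

\section{Introduction}

Let $d\ge2$ and $p\in(0,1)$. Each site of $\Z^d$ is independently open with probability $p$, and otherwise it carries an obstacle. We write $\ob$ for the set of obstacles and $\P$ for its law. Let $(S_t)$ be a discrete-time simple random walk from the origin, with law $\Pr$, and let $\tau$ be its hitting time of $\ob$. When $p$ exceeds the site percolation threshold $p_c$, we denote the infinite open cluster by $\Cinf$ and put $\hP=\P(\cdot\mid 0\in\Cinf)$.

Let $\omega_d$ be the volume of the unit ball of $\R^d$, and $\mu_\circ$ the first Dirichlet eigenvalue of $-\frac1{2d}\Delta$ in that ball. Set
\[
\nu=\log\frac1p,\qquad c_*=\mu_\circ\Big(\frac{\nu\omega_d}{d}\Big)^{2/d},\qquad b_R=\frac{d^2}{2c_*}(\log R)^{1+2/d},\qquad a_n=\frac n{b_n}.
\]
Let $P$ be the transition operator of the walk. For finite $A\subset\Z^d$, let $\mu_1(A)\le\mu_2(A)\le\cdots$ be the eigenvalues of $I-P$ restricted to $A\setminus\ob$, with $\mu_i(A)=\infty$ for $i>|A\setminus\ob|$. With $\Lambda_R=[1,R]^d\cap\Z^d$, define
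\[
F_R(E)=\P(\mu_1(\Lambda_R)\le E),\qquad E_R=\inf\{E:F_R(E)\ge1-e^{-1}\}.
\]
Ding and Xu \cite{DX20} constructed a ball $B_n$, of volume $(1+o(1))d\log_{1/p}n$ and depending only on the environment, in which the conditioned walk localizes (see Theorem~\ref{thm:DX}). Let $x_n$ be its center. Let $\alpha$ be the quenched Lyapunov norm, which gives the exponential cost of travelling among the obstacles (see Lemma~\ref{lem:lyap}).

\begin{thm}\label{thm:main}
Let $d\ge2$ and $p_c<p<1$, and put $Z=\int_{\R^d}e^{-\alpha(x)}dx$. The following hold under $\hP$ as $n\to\infty$.
\begin{enumerate}
\item[(1)] For deterministic times $t_n\in[0,n]$, we have
\[
\min_{t_n\le t\le n}\Pr(S_t\in B_n\mid\tau>n)\to1\quad\text{in probability}
\]
if and only if $t_n/a_n\to\infty$. The condition remains necessary if $B_n$ is replaced by any environment-measurable set of cardinality $o(a_n)$.
\item[(2)] The rescaled center $x_n/a_n$ converges in law to a vector $X$ with density $Z^{-1}e^{-\alpha(x)}$.
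\item[(3)] Jointly with (2), $a_n^{-1}\big(n\log(1-E_{a_n})-\log\Pr(\tau>n)\big)$ converges in law to a variable $Y$ which is independent of $X$ and exceeds $y$ with probability $\exp(-Ze^y)$.
\item[(4)] For each $\theta\ge1$,
\[
\hP\big(|x_{\lfloor\theta n\rfloor}-x_n|\le\sqrt n\big)\to\int_0^\infty\frac{r^{d-1}\,dr}{\int_0^re^{r-v}v^{d-1}dv+\int_r^\infty e^{(r-v)/\theta}v^{d-1}dv}.
\]
\end{enumerate}
\end{thm}

Behind Theorem~\ref{thm:main} is the following description of the bottom of the spectrum, which does not need percolation.

\begin{thm}\label{thm:poisson}
Let $d\ge2$ and $p\in(0,1)$. As $R\to\infty$, we have $E_R\sim c_*(\log R)^{-2/d}$, and the sequence $\big(b_R(\mu_i(\Lambda_R)-E_R)\big)_{i\ge1}$ converges in finite-dimensional distributions to the ordered points of a Poisson process on $\R$ with intensity $e^s\,ds$. In particular, $b_R(E_R-\mu_1(\Lambda_R))$ has a standard Gumbel limit, and $b_R(\mu_2(\Lambda_R)-\mu_1(\Lambda_R))$ has a standard exponential limit.
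\end{thm}

Most of the paper is spent on the next result, from which we deduce the other two.

\begin{thm}\label{thm:ratio}
Let $d\ge2$, $p\in(0,1)$, $A_0>d+2$ and $s\in\R$. For $E>0$ put $\rho=\sqrt{\mu_\circ/E}$ and $\beta(E)=d\nu\omega_d\rho^d/(2E)$. Then, uniformly over integers $L\in[\rho^{d+2},\rho^{A_0}]$,
\[
\frac{F_L\big(E+s/\beta(E)\big)}{F_L(E)}\to e^s\qquad\text{as }E\downarrow0.
\]
\end{thm}

\subsection{Background and related results}

The annealed survival probability, and with it the leading order of the Lifshitz tail, was found by Donsker and Varadhan \cite{DV79}. The quenched theory was developed by Sznitman \cite{Sz98} for Brownian motion among Poissonian obstacles. On the lattice, Antal \cite{An95} proved that $\log\Pr(\tau>n)\sim-c_*n(\log n)^{-2/d}$.

The closest earlier works are those of Ding and Xu. In \cite{DX19} they confined the conditioned walk to a set of poly-logarithmic volume, whose distance from the origin lies between $n(\log n)^{-100d^2}$ and $Cn(\log n)^{-2/d}$. In \cite{DX20} they reduced this set to the ball $B_n$, for times $t\ge Cn(\log n)^{-2/d}$. They asked there for the order of $|x_n|$ and for the scaling limit of the extremal eigenvalues \cite[Section 1.4]{DX20}. Theorems~\ref{thm:main} and~\ref{thm:poisson} answer both questions, which to our knowledge had remained open. Ding, Fukushima, Sun and Xu \cite{DFSX21} proved that the localization ball is free of obstacles and found the limiting one-time distributions of the walk inside it. Their results describe the walk relative to $x_n$, while ours describe $x_n$ itself.

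For Poissonian obstacles, Sznitman obtained bounds on the fluctuations of the principal eigenvalue in \cite{Sz97}. In \cite{Sz23} he proved that, for hard spherical obstacles, the spectral gap of a box of side $R$ is at least of order $(\log R)^{-1-2/d}$, and he predicted that this is its true order. Theorem~\ref{thm:poisson} proves the lattice analogue of this prediction and gives the limit law.

Statements of the form of Theorems~\ref{thm:main} and~\ref{thm:poisson} are known for the Anderson model with several classes of unbounded potentials. See \cite{KLMS09,MOS11} for Pareto tails, \cite{BK16,BKS18} for doubly-exponential tails, and \cite{Ko16} for a survey. Germinet and Klopp \cite{GK13} proved Poisson statistics for unfolded eigenvalues in the Lifshitz regime, for regular single-site laws, in dimension one and for modified models in higher dimensions. For Bernoulli potentials, Poisson statistics in the interior of the spectrum were recently proved in dimension one \cite{Han26}.

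\subsection{From a single ball to its location}

The scale $a_n$ has a simple heuristic explanation. The lowest eigenvalue within distance $R$ of the origin is about $c_*(\log R)^{-2/d}$. Doubling $R$ should lower it by an amount of order $1/b_R$. This raises the logarithm of the survival probability by order $n/b_R$, at a travel cost of order $R$, and the two balance at $R\asymp a_n$.

This reasoning differentiates the Lifshitz asymptotics $\log F_L(E)\sim-\nu\omega_d\rho^d$, whose known error bounds are far too large for that. Theorem~\ref{thm:ratio} says that the differentiation is nevertheless correct. The scale $1/\beta(E)\asymp\rho^{-d-2}$ is the effect of one obstacle at the boundary of a vacant ball of radius $\rho$, so one must also rule out lattice oscillations. These do occur for $d=1$, where $\mu_1$ is a function of the length of the longest open run.

Once Theorem~\ref{thm:ratio} is available, the islands with low eigenvalue form a Poisson process in the limit, and the walk selects the one that minimizes an explicit cost. This part follows the scheme of \cite{KLMS09,MOS11,BKS18}, with the path localization of \cite{DX20} as input.

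\subsection{Two main proof ingredients}

\noindent{\bf Inserting and deleting a layer.} Given $\mu_1(\Lambda_L)\le E$, the principal eigenfunction is close to that of a ball of radius $\rho$. We cut the environment along a hyperplane near the center of the ball, and insert or delete a layer of sites. A Pohozaev identity shows that $\beta\mu_1$ and the logarithm of the probability change by the same amount, which is of order $\rho^{d-1}$. The amounts for the directions $\ee_1$ and $\ee_1+\ee_2$ have ratio $\sqrt2$. Since this is irrational, combining the two moves shows that $s\mapsto\log F_L(E+s/\beta)$ is linear with slope one, up to an error $\rho^{d-1-c}$. These moves play the part of the dilations of the Poisson cloud in \cite{Sz23}, which have no exact lattice counterpart.

\medskip
\noindent{\bf Switches.} To remove the error, we show that the environment contains $\rho^{d-1-o(1)}$ dead-end corridors whose last site has a small, but not too small, effect on $\beta\mu_1$. For a suitable family of them these effects are nearly equal. Flipping their last sites gives an approximate convexity of $\log F_L$, which carries the slope one from the coarse scale down to the scale $s=O(1)$. Counting local patterns to get a ratio limit theorem goes back to Kesten's work on self-avoiding walks \cite{Ke63}. There is also a resemblance to the free sites of Bourgain and Kenig \cite{BoKe05}. In the present model, modifications of the obstacles were used to compare tail probabilities in \cite{DX19,DFSX21}.

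\subsection{Future directions and open problems}

The walk reaches $B_n$ at a time of order $|x_n|$. We do not prove that the ratio converges to a function of the direction of $x_n$, which would describe the transition at times $t\asymp a_n$. The centering $E_R$ is a quantile, and we do not obtain an expansion for it to precision $1/b_R$. Soft obstacles and the Poissonian model are not treated here.

\subsection{Organization}

Section~\ref{sec:prelim} lists the results that we quote. Section~\ref{sec:location} derives Theorems~\ref{thm:main} and~\ref{thm:poisson} from Theorem~\ref{thm:ratio} and Proposition~\ref{prop:structure}. Section~\ref{sec:ball} studies environments with a low eigenvalue and proves that proposition. Section~\ref{sec:layer} carries out the layer argument. Section~\ref{sec:switch} introduces the switches and proves Theorem~\ref{thm:ratio}.

\subsection{Notation convention}

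We write $q=1-p$, $|x|$ for the Euclidean norm, and $B_r(x)=\{y\in\Z^d:|y-x|\le r\}$. For sets, $|\cdot|$ is cardinality or Lebesgue measure. The hitting time of $x$ is $\tau_x$, and $\Pr^x$ is the law of the walk from $x$. Functions on subsets of $\Z^d$ are extended by zero, and $P_A=\one_AP\one_A$. The Dirichlet form is
\[
\DD(f)=\langle f,(I-P)f\rangle=\sum_x\DD_x(f),\qquad \DD_x(f)=\frac1{2d}\sum_{i=1}^d\big(f(x+\ee_i)-f(x)\big)^2 .
\]
The positive constants $c,C$ may change at each occurrence. They depend only on $d$, $p$ and $A_0$. The parameters $n$, $R$ and $\rho$ are always taken large enough.

\section{Preliminaries}\label{sec:prelim}

\noindent{\bf Path localization.} The following combines Theorems 1.1 and 1.2 of \cite{DX20} with the last lemma of that paper (Lemma 6.11 in the arXiv version of July 2018).

\begin{thm}[\cite{DX20}]\label{thm:DX}
Let $p>p_c$. There are constants $C_0,\kappa\ge1$ and environment-measurable discrete balls $B_n$, with centers $x_n$ and volumes $(1+o(1))d\log_{1/p}n$, such that $|x_n|\le C_0n(\log n)^{-2/d}$ with $\hP$-probability tending to one, and both
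\[
\min_{C_0|x_n|\le t\le n}\Pr(S_t\in B_n\mid\tau>n)\quad\text{and}\quad\Pr\Big(\max_{C_0|x_n|\le t\le n}|S_t-x_n|\le(\log n)^\kappa\,\Big|\,\tau>n\Big)
\]
tend to one in $\hP$-probability.
\end{thm}

\noindent{\bf Faber--Krahn inequality.} For a bounded open set $\Omega\subset\R^d$, let $\mu_\Omega$ be the first Dirichlet eigenvalue of $-\frac1{2d}\Delta$. The main theorem of \cite{BDV15} states that
\begin{equation}\label{eq:FK}
|\Omega|^{2/d}\mu_\Omega-\omega_d^{2/d}\mu_\circ\ge c\,\inf\big\{|\Omega\triangle\mathbf B|^2/|\Omega|^2:\ \mathbf B\text{ a ball},\ |\mathbf B|=|\Omega|\big\}.
\end{equation}

\noindent{\bf Standard estimates.} By the local limit theorem, $P^m(x,y)\le Cm^{-d/2}$. For large $m$ we also have $P^m(x,y)+P^{m+1}(x,y)\ge cm^{-d/2}$ when $|x-y|_\infty\le\sqrt m$.

\begin{lemma}\label{lem:lyap}
Let $p>p_c$. There is a norm $\alpha$ on $\R^d$ such that, $\hP$-a.s.,
\[
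-\log\Pr(\tau_x<\tau)=(1+o(1))\alpha(x)\qquad\text{as }|x|\to\infty,\ x\in\Cinf.
\]
\end{lemma}
\begin{proof}
Put $\mathsf a(x)=-\log\Pr(\tau_x\le\tau)$. By \cite[Theorem 1.2(3)]{Mo12}, there is a norm $\alpha$ with the following two properties, $\hP$-a.s. First, $\liminf_{|x|\to\infty}\mathsf a(x)/\alpha(x)\ge1$. Second, the $\sqrt t$-neighborhood of $\{\mathsf a\le t\}$, rescaled by $1/t$, converges in measure to $\{\alpha\le1\}$.

Fix $\epsilon>0$. By the second property, for each large $x$ there is $y$ with $\mathsf a(y)\le\alpha(x)$ and $\epsilon|x|\le|y-x|\le2\epsilon|x|$. Some neighbor $y'\in\Cinf$ of $y$ has $\mathsf a(y')\le\mathsf a(y)+\log(2d)$. By \cite[Theorem 1.1]{AP96}, two sites at distance $r$ are connected, but not by an open path of length at most $Cr$, with probability at most $Ce^{-cr}$. By the Borel--Cantelli lemma, every large $x\in\Cinf$ is therefore joined to $y'$ by an open path of length at most $C\epsilon|x|$. Following this path gives $\mathsf a(x)\le\alpha(x)+C\epsilon|x|$.
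\end{proof}

\begin{lemma}\label{lem:density}
If $p>p_c$, then $\P(|\Cinf\cap B_r(0)|\le cr^d)\le e^{-r^c}$ for large $r$.
\end{lemma}
\begin{proof}
The sites whose open cluster has at least $\sqrt r$ vertices have density at least $\P(0\in\Cinf)$. They occur independently on each coset of $\lceil3\sqrt r\rceil\Z^d$, so Hoeffding's inequality applies to each coset. By \cite{KZ90,GM90}, a given site lies in a finite cluster of size at least $\sqrt r$ with probability at most $e^{-cr^{1/4}}$. A union bound finishes the proof.
\end{proof}

The last lemma is the IMS localization formula.

\begin{lemma}\label{lem:IMS}
Consider a family of sets $A\subset\Z^d$ such that each site lies in at most $C$ of them and each cube of side $r$ is contained in one of them. There are functions $\chi_A$ supported in $A$, with $\sum_A\chi_A^2=1$, such that $\sum_A\DD(\chi_Af)\le\DD(f)+Cr^{-2}\|f\|_2^2$ for all $f\in\ell^2(\Z^d)$.
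\end{lemma}
\begin{proof}
Normalize the functions $1\wedge(\mathrm{dist}(\cdot,A^c)/r)$ so that their squares sum to one. The resulting functions $\chi_A$ are $C/r$-Lipschitz. An edge $\{x,y\}$ contributes $\frac1{2d}f(x)f(y)\sum_A(\chi_A(x)-\chi_A(y))^2$ to $\sum_A\DD(\chi_Af)-\DD(f)$.
\end{proof}

\section{Poisson limit and location of the ball}\label{sec:location}

\subsection{Overview}

In this section we assume Theorem~\ref{thm:ratio} and the following proposition. Its first part is the classical Lifshitz asymptotics.

\begin{proposition}\label{prop:structure}
In the setting of Theorem~\ref{thm:ratio}, the following hold uniformly in $L$.
\begin{enumerate}
\item[(1)] $\log F_L(E)\sim-\nu\omega_d\rho^d$.
\item[(2)] Conditionally on $\mu_1(\Lambda_L)\le E$, with probability tending to one, $\mu_2(\Lambda_L)\ge(1+c)E$ and, if $p>p_c$, the principal eigenfunction is supported in $\Cinf$.
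\end{enumerate}
\end{proposition}

Let $L_0=2\lceil(\log R)^{\kappa+3}\rceil$ and $L=L_0\lceil\log R\rceil$, where we take $\kappa=1$ if $p\le p_c$. A \emph{tile} is a cube $z+\Lambda_L$ with $z\in L\Z^d$. A \emph{patch} is a cube $z+\Lambda_{L_0}$ with $z\in(L_0/2)\Z^d$ that is not contained in a tile. We write $z_A$ for the point $z$ of a tile or patch $A$. Every set of diameter at most $L_0/2$ is contained in a tile or a patch. Put
\[
\hat E_R=\inf\{E:F_L(E)\ge(L/R)^d\},\qquad s(A)=b_R(\mu_1(A)-\hat E_R).
\]
By Proposition~\ref{prop:structure}(1), $\hat E_R\sim c_*(\log R)^{-2/d}$, and hence $\beta(\hat E_R)\sim b_R$. Let $\Pi$ be a Poisson process on $\R^d\times\R$ with intensity $dx\,e^sds$. The next lemma says that the tiles converge to $\Pi$, and that patches and distant tiles can be ignored.

\begin{lemma}\label{lem:tiles}
Fix $K,\eta>0$. The following hold as $R\to\infty$ under $\P$, and also under $\hP$ if $p>p_c$.
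\begin{enumerate}
\item[(1)] On $\{|x|\le K,\ s\le K\}$, the points $(z_A/R,s(A))$, with $A$ a tile, converge in law to $\Pi$.
\item[(2)] With probability tending to one, the tiles and patches with $|z_A|\le KR$ and $s(A)\le K$ are all tiles, no two of them are adjacent, and each has the properties in Proposition~\ref{prop:structure}(2) with $E=\hat E_R+K/b_R$.
\item[(3)] The probability that some tile or patch with $K'\le|z_A|/R\le(\log R)^3$ has $s(A)\le-\eta|z_A|/R$ tends to zero as $R\to\infty$ and then $K'\to\infty$.
\end{enumerate}
\end{lemma}

\subsection{Proof of Lemma~\ref{lem:tiles} and Theorems~\ref{thm:poisson} and~\ref{thm:main}}

\begin{proof}[Proof of Lemma~\ref{lem:tiles}]
Theorem~\ref{thm:ratio}, the definition of $\hat E_R$ and the monotonicity of $F_L$ give, for each fixed $s$,
\begin{equation}\label{eq:tiletail}
F_L(\hat E_R+s/b_R)=(e^s+o(1))(L/R)^d.
\end{equation}
Applying Theorem~\ref{thm:ratio} repeatedly with unit steps, we also get
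\begin{equation}\label{eq:potter}
F_L(\hat E_R-s/b_R)\le Ce^{-s/2}(L/R)^d\qquad\text{for }0\le s\le\sqrt{\log R}.
\end{equation}
Tiles are independent, so \eqref{eq:tiletail} gives (1) under $\P$. Up to probability $o(1)$, the event $\{0\in\Cinf\}$ is determined by a bounded number of tiles around the origin, and these contribute no point. Hence (1) holds under $\hP$. It suffices to prove (2) and (3) under $\P$.

A tile contains $(L/L_0)^d$ disjoint cubes of side $L_0$. So $F_{L_0}(E)\le2(L_0/L)^dF_L(E)$ whenever $F_L(E)\le1/2$. A tile meets at most $C(L/L_0)^{d-1}$ patches, and the expected number of these with $\mu_1\le E$ is thus at most $CF_L(E)/\log R$. With \eqref{eq:tiletail}, this excludes patches in (2). The other claims in (2) follow by union bounds from \eqref{eq:tiletail} and Proposition~\ref{prop:structure}(2). Finally, by \eqref{eq:potter}, the probability in (3) is at most
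\[
C\sum_{K'-1\le j\le(\log R)^3}j^{d-1}\exp\big(-\tfrac12\min(\eta j,\sqrt{\log R})\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poisson}]
Let $\mathcal N(s)$ be the number of $i$ with $\mu_i(\Lambda_R)\le\hat E_R+s/b_R$. Let $\mathcal N'(s)$ be the number of tiles $A$ meeting $\Lambda_R$ with $s(A)\le s$. Fix $s\in\R$ and $\epsilon>0$. We claim that, with probability tending to one,
\begin{equation}\label{eq:count}
\mathcal N'(s)\le\mathcal N(s)\le\mathcal N'(s+\epsilon).
\end{equation}
Work on the event of Lemma~\ref{lem:tiles}(2), with $K$ large. By \eqref{eq:tiletail} we may also assume that the tiles counted by $\mathcal N'(s)$ lie inside $\Lambda_R$. Their principal eigenfunctions $u_A$ have non-adjacent supports, so the first inequality follows from the min-max principle.

For the second, apply Lemma~\ref{lem:IMS} to the tiles and patches. Let $f$ be supported in $\Lambda_R\setminus\ob$ and orthogonal to $\chi_Au_A$ for each tile counted by $\mathcal N'(s+\epsilon)$. Then $\DD(\chi_Af)\ge(\hat E_R+(s+\epsilon)/b_R)\|\chi_Af\|_2^2$ for every tile and patch $A$. We sum over $A$ and use $L_0^{-2}=o(1/b_R)$. The min-max principle then gives \eqref{eq:count}.

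By Lemma~\ref{lem:tiles}(1), this proves the theorem with $\hat E_R$ in place of $E_R$. In particular $F_R(\hat E_R+s/b_R)\to1-\exp(-e^s)$, which implies $E_R=\hat E_R+o(1/b_R)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $R=a_n$, so that $n/R\sim b_R$. Fix $\theta\ge1$, put $m=\lfloor\theta n\rfloor$, and define
\[
Y_n(\theta)=R^{-1}\big(m\log(1-\hat E_R)-\log\Pr(\tau>m)\big).
\]
Replacing $\hat E_R$ by $E_R$ changes this by $o(1)$. Uniformly in $0\le\mu\le2\hat E_R$,
\begin{equation}\label{eq:linear}
\frac mR\log\frac{1-\hat E_R}{1-\mu}=(\theta+o(1))\,b_R(\mu-\hat E_R).
\end{equation}

Let $A$ be one of the tiles in Lemma~\ref{lem:tiles}(2), and let $y\in\Cinf$ be a point where $u_A$ is maximal. Since $u_A/u_A(y)\le1$, we have $\Pr^y(\tau>m)\ge(1-\mu_1(A))^m$. By the strong Markov property, $\Pr(\tau>m)\ge\Pr(\tau_y<\tau)\Pr^y(\tau>m)$. Lemma~\ref{lem:lyap} and \eqref{eq:linear} now give
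\begin{equation}\label{eq:Yupper}
Y_n(\theta)\le(\theta+o(1))s(A)+\alpha(z_A/R)+o(1).
\end{equation}
In particular $Y_n(\theta)$ is bounded above in probability.

Next let $A_*$ be a tile or patch containing $B_{(\log m)^\kappa}(x_m)$. Put $T=\lceil C_0|x_m|\rceil$ and $\bar\mu=\min(\mu_1(A_*),2\hat E_R)$. By Theorem~\ref{thm:DX} and the Markov property at time $T$, with probability tending to one,
\[
\Pr(\tau>m)\le2\sum_{x\in A_*\cap\Cinf}\Pr(\tau_x<\tau)\,|A_*|^{1/2}(1-\bar\mu)^{m-T}.
\]
Since $T\bar\mu=o(|z_{A_*}|+R)$, Lemma~\ref{lem:lyap} and \eqref{eq:linear} give
\begin{equation}\label{eq:Ylower}
Y_n(\theta)\ge(\theta+o(1))\min\big(s(A_*),b_R\hat E_R\big)+(1-o(1))\alpha(z_{A_*}/R)-o(1).
\end{equation}
As $b_R\hat E_R\to\infty$, it follows that $s(A_*)$ is bounded above in probability. By Theorem~\ref{thm:DX} we may assume $|z_{A_*}|\le CR\log R$. Then \eqref{eq:Ylower} and Lemma~\ref{lem:tiles}(3) show that $z_{A_*}/R$ is tight. By Lemma~\ref{lem:tiles}(2), $A_*$ is a tile with probability tending to one.

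The values of $\theta s+\alpha(x)$ at the points of $\Pi$ are almost surely distinct, and finitely many lie below any given level. Let $Y_\theta$ be their minimum and $X_\theta$ the position of the minimizing point. Compare \eqref{eq:Yupper} with \eqref{eq:Ylower}, use Lemma~\ref{lem:tiles}(1), and let $n\to\infty$ and then $K\to\infty$. With probability tending to one, $A_*$ is the tile that minimizes $\theta s(A)+\alpha(z_A/R)$ among those with $|z_A|\le KR$. Therefore
\[
\big(x_{\lfloor\theta n\rfloor}/a_n,\,Y_n(\theta)\big)\to(X_\theta,Y_\theta)\quad\text{in law},
\]
jointly for finitely many $\theta$. Moreover, the probability that the same tile is selected at times $n$ and $\lfloor\theta n\rfloor$ tends to the probability that $X_1=X_\theta$.

The image of $\Pi$ under $(x,s)\mapsto(x,s+\alpha(x))$ is a Poisson process with intensity $e^{-\alpha(x)}dx\,e^ydy$. This proves (2) and (3). A point $(x,s)$ is the minimizer for both $1$ and $\theta$ exactly when $\Pi$ avoids a set of intensity $e^sJ(x)$, where
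\[
J(x)=\int_{\R^d}\exp\big(\max\{\alpha(x)-\alpha(x'),(\alpha(x)-\alpha(x'))/\theta\}\big)\,dx'.
\]
By the Mecke formula, $X_1=X_\theta$ has probability $\iint e^s\exp(-e^sJ(x))\,ds\,dx=\int dx/J(x)$. Polar coordinates for $\alpha$ turn this into the formula in (4).

It remains to prove (1). Sufficiency follows from (2) and Theorem~\ref{thm:DX}. For necessity, suppose that $t_n\le Ka_n$ along a subsequence, and let $D_n$ be an environment-measurable set of cardinality $o(a_n)$. By (2), the event $|x_n|\ge4Ka_n$ has probability bounded away from zero. On this event, a path that is within $(\log n)^\kappa$ of $x_n$ at time $\lceil C_0|x_n|\rceil$ visits at least $|x_n|/2$ distinct sites between $t_n$ and that time. At least $|x_n|/3$ of them lie outside $D_n$. By Theorem~\ref{thm:DX} and averaging over time, with probability bounded away from zero some $t\in[t_n,n]$ has $\Pr(S_t\notin D_n\mid\tau>n)\ge1/(4C_0)$.
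\end{proof}

\section{Environments with a low eigenvalue}\label{sec:ball}

For the rest of the paper we work in the setting of Theorem~\ref{thm:ratio}. Write
\[
\Lambda=\Lambda_L,\qquad E=\mu_\circ\rho^{-2},\qquad V=\omega_d\rho^d,\qquad M=\rho^{d-1},\qquad\beta=\frac{d\nu V}{2E}\asymp\rho^{d+2}.
\]
Let $D=\Lambda\setminus\ob$, let $H=I-P_D$ on $\ell^2(D)$, and let $\mu=\mu_1(\Lambda)$. Let $u\ge0$ be a principal eigenfunction with $\|u\|_2^2=\beta$. With this normalization, the gradient of $u$ is typically of order one in the ball. Finally put
\[
\phi=\beta(\mu-E),\qquad N(h)=\P(\phi\le h).
\]
Theorem~\ref{thm:ratio} asserts that $N(s)/N(0)\to e^s$.

In this section we show that $u$ is close to the eigenfunction of a ball. The use of cubes with few obstacles, of an $\ell^1$ bound outside them, and of \eqref{eq:FK} follows \cite[Section 5]{DX20}. We give proofs because we need estimates conditional on a rare event, and closeness in energy.

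\subsection{Regular environments}

\begin{defn}
Partition $\Z^d$ into cubes of side $\ell=\lfloor\rho^{1/4}\rfloor$. A cube is \emph{sparse} if at most $\rho^{-1/10}\ell^d$ of its sites lie outside $D$. Let $\emp$ be the union of the sparse cubes. An environment is \emph{regular} if $|\emp|\le V(1+\rho^{-1/20})$. It is \emph{very regular} if every environment that differs from it in at most $M$ sites is regular.
\end{defn}

Adding obstacles preserves regularity. Let $\psi$ be the positive, $L^2$-normalized principal eigenfunction of the unit ball, extended by zero.

\begin{lemma}\label{lem:regular}
For $h\ge-\rho^{d-1/2}$,
\[
N(h)\ge e^{-\nu V-C\rho^{d-1/2}},\qquad\P(\ob\text{ is not very regular})\le e^{-\nu V-c\rho^{d-1/20}}=o(N(h)).
\]
\end{lemma}
\begin{proof}
The lattice function $\psi(\cdot/r)$ has Rayleigh quotient $\mu_\circ r^{-2}(1+O(1/r))$. So $\phi\le-\rho^{d-1/2}$ if a fixed ball of radius $\rho+C\rho^{1/2}$ in $\Lambda$ is open. This gives the first bound.

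A cube is sparse with probability at most $\exp(-\ell^d(\nu-C\rho^{-1/10}\log\rho))$, and at most $\rho^C$ cubes meet $\Lambda$. By a union bound over collections of cubes, the probability of not being regular is at most
\[
\exp\big(-V(1+\rho^{-1/20})(\nu-C\rho^{-1/10}\log\rho)\big).
\]
Allowing $M$ sites of $\Lambda$ to be changed multiplies this bound by at most $e^{CM\log\rho}$.
\end{proof}

\begin{lemma}\label{lem:flux}
For $f$ supported in $D$, let $\Phi(f)=\|(H|f|)_+\|_1$. Then
\[
\Phi(f)\le\|Hf\|_1,\qquad\sum_{x\notin D}P|f|(x)\le\Phi(f),\qquad\sum_{x\notin\emp}|f(x)|\le C\rho^{3/5}\Phi(f).
\]
\end{lemma}
\begin{proof}
The first bound holds because $H|f|\le|Hf|$. The second holds because its left side equals $\sum_{x\in D}H|f|(x)$. For the third, put $m=\ell^2+1$. By the local limit theorem, a walk from $x\in D\setminus\emp$ leaves $D$ within $m$ steps with probability at least $c\rho^{-1/10}$. Hence
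\[
c\rho^{-1/10}\sum_{x\notin\emp}|f(x)|\le\langle|f|,\one_D-P_D^m\one_D\rangle=\sum_{i<m}\langle H|f|,P_D^i\one_D\rangle\le m\Phi(f).\qedhere
\]
\end{proof}

Let $\tilde f$ denote the multilinear interpolation of a lattice function $f$. By convexity, $\frac1{2d}\|\nabla\tilde f\|_2^2\le\DD(f)$. Comparison with the piecewise constant extension gives $\|\tilde f\|_2=\|f\|_2+O(\DD(f)^{1/2})$. By equivalence of norms on a unit cube, $\|f\|_2\le C\|\tilde f\|_2$ and $\DD(f)\le C\|\nabla\tilde f\|_2^2$.

\begin{lemma}\label{lem:sub}
Let $\ob$ be regular. Let $f\ge0$ be supported in $D$, with $\|f\|_2^2=\beta$ and $Hf\le\mu'f$ for some $\mu'\le2E$. Then
\begin{equation}\label{eq:norms}
\|f\|_1\le C\rho^{d+1},\qquad\|f\|_\infty\le C\rho,\qquad\sum_{x\notin\emp}f(x)\le C\rho^{d-2/5}.
\end{equation}
Moreover, the open set $\Omega=\{\tilde f>\rho^{1/2}\}$ satisfies
\begin{equation}\label{eq:Omega}
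\mu_\Omega\le(1+C\rho^{-1/4})\mu',\qquad\big|\Omega\setminus(\{f>1\}+[0,1)^d)\big|\le CM.
\end{equation}
In particular, $|\Omega|\le|\emp\cap\{f>1\}|+C\rho^{d-2/5}$.
\end{lemma}
\begin{proof}
We have $\Phi(f)\le2E\|f\|_1$. So Lemma~\ref{lem:flux} gives $\|f\|_1\le(|\emp|\beta)^{1/2}+C\rho^{-7/5}\|f\|_1$. This proves the first bound in \eqref{eq:norms}, and then the third. The second follows from $f\le(1-2E)^{-m}P^mf$ with $m=\lfloor\rho^2\rfloor$.

The function $(\tilde f-\rho^{1/2})_+\in H_0^1(\Omega)$ has energy at most $\DD(f)\le\mu'\beta$. Its squared $L^2$-distance from $\tilde f$ is at most $\rho^{1/2}\|f\|_1\le C\rho^{-1/2}\beta$. This bounds $\mu_\Omega$. If $x+[0,1)^d$ meets $\Omega$ and $f(x)\le1$, then the edges of this unit cube contribute at least $c\rho$ to $\DD(f)\le C\rho^d$. There are at most $CM$ such cubes.
\end{proof}

The next lemma is proved by the argument of the Krahn--Szeg\H{o} inequality.

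\begin{lemma}\label{lem:gap}
If $\ob$ is regular, then $\mu\ge(1-C\rho^{-1/20})E$ and $\mu_2(\Lambda)\ge(2^{2/d}-o(1))E$.
\end{lemma}
\begin{proof}
We may assume that the eigenvalue in question is at most $2E$. The first bound follows from Lemma~\ref{lem:sub} and \eqref{eq:FK}. For the second, let $v$ be an eigenfunction for $\mu_2(\Lambda)$ orthogonal to $u$. Take the pair $v_+,v_-$ if $v$ changes sign, and the pair $|v|,u$ otherwise. These two functions have disjoint supports and satisfy $Hf\le\mu_2(\Lambda)f$. After normalization, one of them has $|\Omega|\le(\frac12+o(1))V$ by Lemma~\ref{lem:sub}. Now apply \eqref{eq:FK}.
\end{proof}

\subsection{Asymptotic ball}

\begin{lemma}\label{lem:ball}
Let $\ob$ be regular, with $\phi\le\rho^{d-1/2}$, and put $W=\{u>1\}$. There is $x_*\in\Z^d$ such that, with $B=B_\rho(x_*)$ and $U(x)=\beta^{1/2}\rho^{-d/2}\psi((x-x_*)/\rho)$, the function
\[
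\err(x)=\DD_x(u-U)+\rho^{-2}(u-U)^2(x)+\one_{W\triangle B}(x)+u(x)^2\one_{W^c}(x)
\]
satisfies $\sum_x\err(x)\le\rho^{d-1/200}$. In particular, $B$ meets $\Lambda$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:sub} to $u$. Each of $|\emp|$, $|W|$ and $|\Omega|$ is at most $V(1+C\rho^{-1/20})$, and $\mu_\Omega\le(1+C\rho^{-1/4})E$. By \eqref{eq:FK}, $|\Omega|\ge V(1-C\rho^{-1/4})$, and $\Omega$ differs in volume by at most $C\rho^{d-1/40}$ from a ball of radius $\rho$. We may take the center $x_*$ of this ball in $\Z^d$. By \eqref{eq:Omega} and the bound on $|W|$, we get $|W\triangle B|\le C\rho^{d-1/40}$. The last assertion of Lemma~\ref{lem:sub} gives $|\emp\setminus W|\le C\rho^{d-1/20}$. So by \eqref{eq:norms},
\[
\sum_{W^c}u^2\le|\emp\setminus W|+\sum_{\emp^c}u\le C\rho^{d-1/20},\qquad\sum_{B^c}u^2\le C\rho^{d+2-1/40}.
\]

Let $g(y)=\beta^{-1/2}\rho^{d/2}\tilde u(x_*+\rho y)$ and $\eta=\rho^{-1/160}$. Then
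\[
\|g\|_2=1+O(\eta),\qquad\tfrac1{2d}\|\nabla g\|_2^2\le\mu_\circ+C\eta,\qquad\|g\one_{|y|>1}\|_2\le C\eta^2.
\]
Let $\chi$ equal one on $\{|y|\le1\}$, vanish on $\{|y|\ge1+\eta\}$, and be linear in $|y|$ in between. Then $\|g\nabla\chi\|_2\le C\eta$. So the Rayleigh quotient of $\chi g$ is within $C\eta$ of the first eigenvalue $\mu_\circ(1+\eta)^{-2}$ of the ball of radius $1+\eta$. By the spectral gap of that ball, $\chi g$ is within $C\eta^{1/2}$ in $H^1$ of its principal eigenfunction, and hence of $\psi$. Also $\frac1{2d}\|\chi\nabla g\|_2^2\ge\mu_\circ-C\eta$, so that
\[
\|(1-\chi)\nabla g\|_2^2\le\|\nabla g\|_2^2-\|\chi\nabla g\|_2^2\le C\eta .
\]
Thus $\|g-\psi\|_{H^1}^2\le C\eta$, that is, $\|\nabla(\tilde u-U)\|_2^2+\rho^{-2}\|\tilde u-U\|_2^2\le C\eta\rho^d$.

The function $U$ is $C$-Lipschitz, and its second derivatives are $O(1/\rho)$ off the sphere. Hence $\|\nabla(\tilde U-U)\|_2^2+\rho^{-2}\|\tilde U-U\|_2^2\le CM$. So the first two terms of $\err$ sum to at most $C\eta\rho^d$.
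\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:structure}]
The lower bound in (1) is in Lemma~\ref{lem:regular}. For fixed $\epsilon>0$, Lemmas~\ref{lem:regular} and~\ref{lem:gap} give $F_L((1-\epsilon)E)\le e^{-\nu V}$. Applying this with $E/(1-\epsilon)$ in place of $E$, and $A_0+1$ in place of $A_0$, gives the upper bound.

Given $\phi\le0$, the environment is regular with probability $1-o(1)$, and then Lemma~\ref{lem:gap} bounds $\mu_2(\Lambda)$. In this case $\mu$ is simple, so the support of $u$ is connected. By Lemma~\ref{lem:ball} it contains all but $o(\rho^d)$ sites of $B$. For $p>p_c$, consider the event that some ball $B_\rho(x)$ meeting $\Lambda$ contains at most $c\rho^d$ sites of $\Cinf$. It has probability $o(1)$ by Lemma~\ref{lem:density}. It is decreasing in the set of open sites, while $\{\phi\le0\}$ is increasing. By the Harris inequality its conditional probability is also $o(1)$. Off this event, the support of $u$ meets $\Cinf$ and so is contained in it.
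\end{proof}

\section{Inserting and deleting a layer}\label{sec:layer}

The goal of this section is the following coarse form of Theorem~\ref{thm:ratio}.

\begin{proposition}\label{prop:coarse}
There is $c_0\in(0,1)$ such that for all $h,h'\in[-M,M]$,
\[
\big|\log N(h')-\log N(h)-(h'-h)\big|\le M\rho^{-c_0}.
\]
\end{proposition}

Put $\sigma_0=\nu\omega_{d-1}\rho^{d-1}$ and $\Theta=M\rho^{-1/1000}$. We deduce the proposition from four special cases.

\begin{lemma}\label{lem:layer}
For $|h|\le\rho^{d-1/2}$ and $\sigma\in\{\sigma_0,\sqrt2\sigma_0\}$,
\[
\log N(h\pm\sigma+\Theta)\ge\log N(h)\pm\sigma-\Theta.
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:coarse}]
Let $J=\lfloor\rho^{1/2000}\rfloor$ and $x=h'-h-3J\Theta$. Since $\sqrt2$ has bounded partial quotients, the points $j\sqrt2$ with $0\le j\le J$ are $C/J$-dense modulo one. So there are integers $i,j$ with
\[
|i|+|j|\le3J,\qquad x-CM/J\le(i+j\sqrt2)\sigma_0\le x.
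\]
Starting from $h$, apply Lemma~\ref{lem:layer} a total of $|i|+|j|$ times. All levels visited have modulus at most $CJM\le\rho^{d-1/2}$, and the last one is at most $h'$. As $N$ is nondecreasing,
\[
\log N(h')\ge\log N(h)+h'-h-6J\Theta-CM/J.
\]
Exchanging $h$ and $h'$ completes the proof, with $c_0=1/3000$.
\end{proof}

The next identity is the reason why the changes of eigenvalue and of entropy agree.

\begin{lemma}\label{lem:poho}
The integral of $\frac1{2d}|\nabla U|^2-EU^2$ over any hyperplane through $x_*$ equals $-\sigma_0$.
\end{lemma}
\begin{proof}
Take $x_*=0$. In the ball of radius $\rho$ we have $\Delta U=-2dEU$, so the tensor
\[
T_{ij}=\Big(\frac1{2d}|\nabla U|^2-EU^2\Big)\delta_{ij}-\frac1d\partial_iU\partial_jU
\]
is divergence free. On the sphere, $Tx=-\varpi x$, where $\varpi$ is the constant value of $\frac1{2d}|\nabla U|^2$ there. The divergence theorem for the field $Tx$ gives $-2E\beta=\int\mathrm{tr}\,T=-\varpi\cdot d\cdot V$. Hence $\varpi=\nu$ by the definition of $\beta$. Now apply the divergence theorem to $T\ee_1$ on the half ball $\{x_1>0\}$. It gives $\int_{x_1=0}T_{11}=-\nu\omega_{d-1}\rho^{d-1}$. Since $U$ is radial, $\partial_1U=0$ on $\{x_1=0\}$, and the direction of the hyperplane does not matter.
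\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:layer}]
Take $\nn\in\{\ee_1,\ee_1+\ee_2\}$ with $\sigma=|\nn|\sigma_0$, and put $\eta=\rho^{-1/800}$.

\smallskip
\noindent{\bf Step 1: choice of the layer.} Let $\ob$ be regular with $\phi\le h$. By Lemma~\ref{lem:ball} and averaging, there is an integer $j$ such that
\begin{equation}\label{eq:goodlayer}
|j-x_*\cdot\nn|\le\eta^2\rho,\qquad\sum_{x:|x\cdot\nn-j|\le10}\err(x)\le C\eta^2M.
\end{equation}
There are at most $\rho^C$ possible pairs $(x_*,j)$. By Lemma~\ref{lem:regular} we can fix a deterministic pair for which the event
\[
\mathcal A=\{\ob\text{ is regular},\ \phi\le h,\ \text{\eqref{eq:goodlayer} holds}\}
\]
has $\P(\mathcal A)\ge\rho^{-C}N(h)$. Let
\[
\Sigma=\{x:j\le x\cdot\nn<j+|\nn|^2\},\qquad\Sigma^+=\{x:|x\cdot\nn-j|\le5\}.
\]
The translates of $\Sigma$ by multiples of $\nn$ partition $\Z^d$, so $\Sigma$ has $|\nn|$ sites per unit area. Thus $\nu|B\cap\Sigma|=\sigma+O(\eta M)$. We claim that on $\mathcal A$,
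\begin{equation}\label{eq:layersums}
\begin{gathered}
\sum_{x\in\Sigma^+}\DD_x(u)\le CM,\qquad\sum_{x\in\Sigma^+}(u(x+\nn)-u(x))^2\le C\eta^2M,\\
\sum_{x\in\Sigma}\big(\DD_x(u)-\mu u(x)^2\big)=-\sigma+O(\eta M).
\end{gathered}
\end{equation}
By \eqref{eq:goodlayer} and the Cauchy--Schwarz inequality, it suffices to check these with $U$ in place of $u$. The first is then clear. For the second, $U$ is a $C/\rho$-Lipschitz function of $|x-x_*|^2$, so $|U(x+\nn)-U(x)|\le C\eta^2$ on $\Sigma^+$. For the third, $\mu=E(1+O(\eta))$ by Lemma~\ref{lem:gap}, and the sum is a Riemann sum for $|\nn|$ times the integral in Lemma~\ref{lem:poho}. The displacement of the hyperplane by at most $\eta^2\rho$ contributes $O(\eta M)$.

\smallskip
\noindent{\bf Step 2: test functions.} Define
\[
\iota_+(x)=x-\nn\one_{\{x\cdot\nn\ge j+|\nn|^2\}},\qquad\iota_-(x)=x+\nn\one_{\{x\cdot\nn\ge j\}},\qquad f_\pm=u\circ\iota_\pm .
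\]
The map $\iota_+$ covers $\Sigma$ twice, and $\iota_-$ omits $\Sigma$. Both cover every other site once. We have $\DD_x(f_\pm)=\DD_{\iota_\pm(x)}(u)$ unless some edge $\{x,x+\ee_i\}$ crosses the cut. On such an edge, the increments of $f_\pm$ and of $u$ differ by $|u(y+\nn)-u(y)|$ for a nearby $y\in\Sigma^+$. Since $\DD(u)=\mu\|u\|_2^2$, it follows from \eqref{eq:layersums} and the Cauchy--Schwarz inequality that
\begin{equation}\label{eq:test}
\DD(f_\pm)-\mu\|f_\pm\|_2^2=\mp\sigma+O(\eta M),\qquad\|f_\pm\|_2^2=\beta\pm\sum_\Sigma u^2=\beta(1+O(1/\rho)).
\end{equation}
Each $f_\pm$ is supported in a fixed cube of side $L+1$. Lemma~\ref{lem:IMS}, applied to overlapping cubes of side $L$, gives for every $E'$
\begin{equation}\label{eq:boxsize}
F_{L+1}(E')\le CF_L(E'+CL^{-2})\le CF_L(E'+1/\beta).
\end{equation}

\smallskip
\noindent{\bf Step 3: deletion.} The environment $\ob_-=\iota_-^{-1}(\ob)$ has law $\P$ and is independent of $\ob\cap\Sigma$. The function $f_-$ vanishes on $\ob_-$. On $\mathcal A$ its Rayleigh quotient is at most $E+(h+\sigma+C\eta M)/\beta$, by \eqref{eq:test}. On $\mathcal A$ we also have $|\ob\cap B\cap\Sigma|\le C\eta^2M$, because $W$ is open. This last event has probability at most $e^{-\sigma+C\eta M}$. By independence,
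\[
\P(\mathcal A)\le e^{-\sigma+C\eta M}F_{L+1}\big(E+(h+\sigma+C\eta M)/\beta\big).
\]
With \eqref{eq:boxsize}, this proves the lemma for the sign $+$.

\smallskip
\noindent{\bf Step 4: insertion.} Let $\ob_+$ agree with $\iota_+^{-1}(\ob)$ off $\Sigma+\nn$, and sample it afresh on $\Sigma+\nn$. It has law $\P$. Given $\ob\in\mathcal A$, the set $(W\cap\Sigma)+\nn$ is open in $\ob_+$ with probability $p^{|W\cap\Sigma|}\ge e^{-\sigma-C\eta M}$. In that case $f_+-g$ vanishes on $\ob_+$, where $g$ is the restriction of $f_+$ to $(\Sigma\setminus W)+\nn$. By \eqref{eq:goodlayer}, $\|g\|_2^2\le C\eta^2M$. By \eqref{eq:layersums}, $f_+$ has energy at most $CM$ on the edges touching $\Sigma+\nn$. Hence $f_+-g$ also satisfies the estimates for $f_+$ in \eqref{eq:test}. Therefore
\[
F_{L+1}\big(E+(h-\sigma+C\eta M)/\beta\big)\ge e^{-\sigma-C\eta M}\P(\mathcal A).
\]
With \eqref{eq:boxsize}, this proves the lemma for the sign $-$.
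\end{proof}

\section{Ratio limit theorem}\label{sec:switch}

In this section an environment means its restriction to $\Lambda$. We call it \emph{admissible} if it is regular and $\mu\le2^{1/d}E$. In that case $\mu$ is simple by Lemma~\ref{lem:gap}, and $u$ satisfies \eqref{eq:norms}. In particular,
\begin{equation}\label{eq:Hu}
\|Hu\|_1=\mu\|u\|_1\le CM.
\end{equation}
We first bound the response of $u$ to a change of the environment. We then show that there are many switches, select a family of them with nearly equal effects, and count the ways to flip them.

\subsection{Stability of the eigenfunction}

\begin{lemma}\label{lem:stable}
Let $\ob$ and $\ob'$ be admissible, and use primes for the objects attached to $\ob'$. Put $\bb=\sum_{x\in D\triangle D'}Pu'(x)$. Then
\[
\|u-u'\|_\infty\le C\bb\log\rho,\qquad\sum_{x\notin D}P|u-u'|(x)\le C\bb.
\]
\end{lemma}
\begin{proof}
Let $v=u'\one_D$. Since $u'\le2Pu'$, we have $\|u'-v\|_1\le2\bb$. The function $(H-\mu')v$ equals $P(u'-v)$ on $D\cap D'$ and $-Pv$ on $D\setminus D'$, so its $\ell^1$-norm is at most $3\bb$. Write $v=\xi u+f$ with $f\perp u$, and note that $\xi\ge0$. Then $g=(H-\mu')f$ is the projection of $(H-\mu')v$ onto $u^\perp$. Since $\|u\|_1\|u\|_\infty\le C\beta$, we get $\|g\|_1\le C\bb$.

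We claim that $\|f\|_1\le C\rho^2\bb$. Let $\mathsf T=P_D/(1-\mu')$ and $m=\lfloor\rho^2\rfloor$. Then $\|\mathsf T^i\|_{1\to1}\le C$ for $i\le m$, and $\|\mathsf T^m\|_{1\to2}\le C\rho^{-d/2}$. Iterating the equation for $f$ gives
\[
f=\frac1{1-\mu'}\sum_{i<m}\mathsf T^ig+f_1,\qquad f_1=\mathsf T^mf.
\]
The sum has $\ell^1$-norm at most $C\rho^2\bb$. Also $f_1\perp u$ and $(H-\mu')f_1=\mathsf T^mg$. By Lemma~\ref{lem:gap}, $H-\mu'\ge cE$ on $u^\perp$, so $\|f_1\|_2\le C\rho^{2-d/2}\bb$. Lemma~\ref{lem:flux} now gives
\[
\|f_1\|_1\le|\emp|^{1/2}\|f_1\|_2+C\rho^{3/5}\|Hf_1\|_1\le C\rho^2\bb+C\rho^{-7/5}\|f_1\|_1,
\]
which proves the claim. It follows that $\|Hf\|_1\le\mu'\|f\|_1+\|g\|_1\le C\bb$.

Next, $\xi^2\beta=\|v\|_2^2-\langle f,v\rangle$, and so
\[
\beta|1-\xi|\le\beta|1-\xi^2|\le\|u'\|_\infty\big(\|u'-v\|_1+\|f\|_1\big)\le C\rho^3\bb.
\]
Thus $|1-\xi|\le C\bb/M$, and \eqref{eq:Hu} yields $\|H(v-u)\|_1\le C\bb$. The entries of $H^{-1}$ are bounded by the Green's function of $\Lambda$, which is at most $C\log\rho$. This and Lemma~\ref{lem:flux} give the two bounds for $v-u$. They pass to $u'-u$ because $\|u'-v\|_1\le2\bb$.
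\end{proof}

\subsection{Switches}

Set
\[
k=\lceil(\log\log\rho)^2\rceil,\qquad a_-=\exp(-k^{d+1}),\qquad a_+=(\log\rho)^2.
\]
Every fixed power of $k$ is $o(\log\rho)$, while $e^k$ exceeds every fixed power of $\log\rho$. Partition $\Lambda$ into boxes with side lengths in $[4k,8k]$, called \emph{cells}. In each cell $Q$ fix a site $z_Q$ closest to its center. Let $Q^+$ consist of $Q$ and the neighbors of its sites.

\begin{defn}
The \emph{corridor} of a cell $Q$ is $\{z_Q+i\ee_1:0\le i\le k\}$, and its \emph{tip} is $z_Q+k\ee_1$. Its \emph{walls} are the site $z_Q+(k+1)\ee_1$ and the sites $x\pm\ee_r$, with $x$ in the corridor and $2\le r\le d$. The cell is a \emph{switch} if all its walls are obstacles and all its other sites, except possibly the tip, are open.
\end{defn}

The open sites of a switch are connected within the cell. Flipping the tip of a switch does not change the set of switches. Since $z_Q$ is adjacent to a wall, every function $f$ satisfies
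\begin{equation}\label{eq:wall}
\sum_{Q\text{ switch}}|f(z_Q)|\le2d\sum_{x\notin D}P|f|(x).
\end{equation}
By Lemma~\ref{lem:flux} and \eqref{eq:Hu}, it follows that in an admissible environment
\begin{equation}\label{eq:total}
\sum_{Q\text{ switch}}u(z_Q)\le CM,\qquad\sum_{Q\text{ switch}}u(z_Q)^2\le C\rho^d.
\end{equation}

\begin{lemma}\label{lem:flip}
There is a deterministic $\gamma\in[e^{-Ck},e^{-k}]$ such that the following hold for admissible $\ob$.
\begin{enumerate}
\item[(1)] For each switch $Q$, we have $Pu(z_Q+k\ee_1)\le e^{-k}u(z_Q)$.
\item[(2)] Let $\mathcal Y$ be a set of switches whose tips are all open (sign $+$) or all closed (sign $-$). After these tips are flipped, the new value $\phi'$ of $\phi$ satisfies
\[
\phi'\le\phi+\big(\pm1+Ck\rho^{-2}\big)\,\gamma\sum_{Q\in\mathcal Y}u(z_Q)^2.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Define $\vartheta$ by $\cosh\vartheta=d(1-\mu)$, and note that $\vartheta>1$. Let $m=k+1$ if the tip of $Q$ is open, and $m=k$ otherwise. Solving the eigenvalue equation in the corridor gives
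\begin{equation}\label{eq:corridor}
u(z_Q+i\ee_1)=u(z_Q)\frac{\sinh((m-i)\vartheta)}{\sinh(m\vartheta)}\le e^{-i}u(z_Q),\qquad0\le i\le m.
\end{equation}
This proves (1). For (2), let $f$ equal $u$, except that in the corridors of $\mathcal Y$ it is given by \eqref{eq:corridor} with the other value of $m$. Then $f$ vanishes on the new obstacles. It satisfies $Pf=(1-\mu)f$ on its support, except at the sites $z_Q$ with $Q\in\mathcal Y$. Computing the defect at these sites, we find
\[
\DD(f)-\mu\|f\|_2^2=\pm\gamma(\vartheta)\sum_{Q\in\mathcal Y}u(z_Q)^2,
\]
where
\[
\gamma(\vartheta)=\frac1{2d}\Big(\frac{\sinh k\vartheta}{\sinh(k+1)\vartheta}-\frac{\sinh(k-1)\vartheta}{\sinh k\vartheta}\Big)=\frac{\sinh^2\vartheta}{2d\sinh(k\vartheta)\sinh((k+1)\vartheta)}.
\]
Let $\gamma=\gamma(\vartheta_0)$, where $\cosh\vartheta_0=d$. Then $\gamma(\vartheta)=\gamma(1+O(k\rho^{-2}))$. By \eqref{eq:total} and \eqref{eq:corridor}, $\|f\|_2^2=\beta(1+O(\rho^{-2}))$. Using $f$ as a test function gives (2).
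\end{proof}

From now on, fix $\epsilon=c_0/10$ and let $|h|\le M/2$. All estimates are uniform in $h$.

\begin{lemma}\label{lem:many}
Conditionally on $\phi\le h$, with probability $1-o(1)$ there are at least $M\rho^{-\epsilon}$ switches with $u(z_Q)\in[a_-,a_+]$.
\end{lemma}
\begin{proof}
We show that any admissible environment has many cells that can be turned cheaply into such switches. We then compare probabilities using Proposition~\ref{prop:coarse}.

\smallskip
\noindent{\bf Step 1: candidates.} Put $K=k^{d+1}$. Call a cell a \emph{candidate} if $1\le\max_{Q^+}u\le K$. We claim that an admissible environment has at least $cMk^{1-d}$ candidates.

Since $\beta\le\|u\|_1+\|u\|_\infty^2|\{u>1\}|$, we have $|\{u>1\}|\ge c\rho^d$. By the Loomis--Whitney inequality, at least $cM$ lines in some coordinate direction meet $\{u>1\}$. Taking the last such site on each line, we find at least $cMk^{1-d}$ cells with $\min_{Q^+}u\le1<\max_{Q^+}u$. If such a cell is not a candidate, then $u\wedge K$ increases by at least $K-1$ along a path of length at most $Ck$ in $Q^+$. This path contributes at least $cK^2/k$ to
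\[
\DD(u\wedge K)\le\langle u\wedge K,Hu\rangle\le CKM.
\]
So at most $CkM/K=CMk^{-d}$ of these cells fail to be candidates, and the claim follows.

\smallskip
\noindent{\bf Step 2: one surgery.} A \emph{surgery} turns a candidate $Q$ into a switch with open tip, and leaves the environment outside $Q$ unchanged. Let $\ob'$ be the result. Since $(H-\mu)u=0$, the test function $f=u\one_{Q^c}$ satisfies $\DD(f)-\mu\|f\|_2^2\le\DD(u\one_Q)\le2|Q|K^2$. Hence
\begin{equation}\label{eq:cost}
\phi'\le\phi+Ck^{3d+2}.
\end{equation}
Suppose that $\ob'$ is also admissible. Lemma~\ref{lem:stable}, applied in both directions, shows that $\max_{Q^+}u'$ and $\max_{Q^+}u$ agree within a factor $Ck^d\log\rho$. The values of $u'$ at adjacent sites of $D'$ agree within a factor $2d$, and $Q^+\cap D'$ is connected. Therefore
\[
2a_-\le u'(z_Q)\le a_+/2.
\]
Let $w:\R\to[0,1]$ be $1/a_-$-Lipschitz, equal to one on $[2a_-,a_+/2]$, and zero off $[a_-,a_+]$. Define
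\[
\mathcal Z(\ob)=\sum_{Q'\text{ switch}}w(u(z_{Q'})).
\]
The new switch contributes one to $\mathcal Z(\ob')$. Apply Lemma~\ref{lem:stable} with $\ob$ and $\ob'$ exchanged, so that $\bb\le|Q|K$. With \eqref{eq:wall} it gives
\begin{equation}\label{eq:Zlip}
\mathcal Z(\ob')\le\mathcal Z(\ob)+1+C|Q|K/a_-=\mathcal Z(\ob)+\rho^{o(1)}.
\end{equation}

\smallskip
\noindent{\bf Step 3: iteration.} Let $m=\lceil M\rho^{-\epsilon}\rceil$. Let $\mathcal A_0$ be the set of very regular environments with $\phi\le h$ and $\mathcal Z\le m$. Let $\mathcal A_i$ be the set of environments obtained from these by $i$ successive surgeries. For $i\le m$, fewer than $M$ sites have been changed. So by induction, using \eqref{eq:cost} and \eqref{eq:Zlip}, the members of $\mathcal A_i$ are admissible and satisfy
\[
\phi\le h+Cmk^{3d+2}\le M,\qquad\mathcal Z\le M\rho^{-\epsilon+o(1)}.
\]
Each $\ob\in\mathcal A_i$ admits at least $cMk^{1-d}$ surgeries. Given $\ob'\in\mathcal A_{i+1}$, there are at most $\mathcal Z(\ob')$ choices for the cell $Q$ of the last surgery. The environments that agree with $\ob'$ off $Q$ have total probability at most $e^{Ck^d}\P(\{\ob'\})$. Hence, for $i<m$,
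\[
\P(\mathcal A_i)\le\frac{M\rho^{-\epsilon+o(1)}e^{Ck^d}}{cMk^{1-d}}\,\P(\mathcal A_{i+1})\le\rho^{-\epsilon/2}\,\P(\mathcal A_{i+1}).
\]
By Proposition~\ref{prop:coarse},
\[
\P(\mathcal A_0)\le\exp\big(-\tfrac\epsilon2m\log\rho+Cmk^{3d+2}+M\rho^{-c_0}\big)N(h)=o(N(h)).
\]
Together with Lemma~\ref{lem:regular}, this proves the lemma.
\end{proof}

\subsection{A family of switches with equal effects}

For the counting argument we need a family of switches on which $u(z_Q)$ is nearly constant. The family must not change when its own tips are flipped, so we cannot select it using $u$ itself. We use instead a reference environment in which the tips of a sparse random set of switches are closed.

Let $\sam$ contain each cell with probability $\rho^{-4\epsilon}$, independently of the other cells and of $\ob$. We keep the symbol $\P$ for the joint law. Let $\ob^\sam$ be obtained from $\ob$ by closing the tips of all switches in $\sam$, and let $u^\sam$ be its eigenfunction. Cover $[a_-/2,2a_+]$ by $O(k^{d+2})$ consecutive intervals $[a,(1+1/k)a)$ with $a\in[a_-/2,2a_+]$. Choose the first interval that contains $u^\sam(z_Q)$ for the largest number of switches $Q\in\sam$. Let $a$ be its left endpoint and $\mathcal X$ the set of these switches. If $\ob^\sam$ is not admissible, set $\mathcal X=\varnothing$ and $a=1$. By construction,
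\begin{equation}\label{eq:invariant}
\text{flipping tips of members of $\mathcal X$ changes neither $\mathcal X$ nor $a$.}
\end{equation}
Call $Q\in\mathcal X$ \emph{typical} if $|u(z_Q)/a-1|\le4/k$, and put $\zeta=\rho^{-\epsilon}$. Let $G$ be the event that $\ob$ is admissible, $\phi\le h$, $|\mathcal X|\ge M\rho^{-6\epsilon}$, and at most $\zeta|\mathcal X|$ members of $\mathcal X$ are not typical.

\begin{lemma}\label{lem:family}
We have $\P(G)=(1-o(1))N(h)$.
\end{lemma}
\begin{proof}
Fix a regular $\ob$ with $\phi\le h$ for which the conclusion of Lemma~\ref{lem:many} holds. It suffices to show that $G$ has probability $1-o(1)$ over the choice of $\sam$. By Lemma~\ref{lem:flip}(2) and \eqref{eq:total}, closing any set of tips raises $\phi$ by at most $C\gamma\rho^d=o(\beta E)$. So $\ob^\sam$ is admissible for every $\sam$. Apply Lemma~\ref{lem:stable} to the pair $(\ob^\sam,\ob)$. With Lemma~\ref{lem:flip}(1) and \eqref{eq:wall}, it gives
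\begin{equation}\label{eq:sample}
\sum_{Q\text{ switch}}|u^\sam(z_Q)-u(z_Q)|\le C\sum_{Q\in\sam\text{ switch}}u(z_Q).
\end{equation}
By \eqref{eq:total}, the right side has mean at most $CM\rho^{-4\epsilon}$.

Call a switch $Q$ \emph{exceptional} if $|u^{\sam\setminus\{Q\}}(z_Q)-u(z_Q)|>a_-/k$. By \eqref{eq:sample}, the mean number of exceptional switches outside $\sam$ is at most $M\rho^{-4\epsilon+o(1)}$. Whether $Q$ is exceptional is independent of whether $Q\in\sam$. So the mean number of exceptional switches in $\sam$ is at most $M\rho^{-8\epsilon+o(1)}$. With probability $1-o(1)$, then, $\sam$ contains at most $M\rho^{-7\epsilon}$ exceptional switches. By Chebyshev's inequality, with probability $1-o(1)$ it also contains at least $\frac12M\rho^{-5\epsilon}$ switches with $u(z_Q)\in[a_-,a_+]$. Assume that both events hold.

The environments $\ob^{\sam\setminus\{Q\}}$ and $\ob^\sam$ differ at most at the tip of $Q$. Hence Lemma~\ref{lem:stable}, Lemma~\ref{lem:flip}(1) and \eqref{eq:wall} show that every non-exceptional switch $Q\in\sam$ satisfies
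\[
|u^\sam(z_Q)-u(z_Q)|\le a_-/k+Ce^{-k}u^\sam(z_Q).
\]
It follows that at least $\frac13M\rho^{-5\epsilon}$ switches in $\sam$ have $u^\sam(z_Q)\in[a_-/2,2a_+]$. Thus $|\mathcal X|\ge M\rho^{-6\epsilon}$. The same inequality shows that every non-exceptional member of $\mathcal X$ is typical. So at most $M\rho^{-7\epsilon}\le\zeta|\mathcal X|$ members are not typical.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ratio}}

Let $\delta=\gamma a^2$, which is approximately the effect on $\phi$ of one typical switch. By the choice of $k$, we have $\rho^{-o(1)}\le\delta\le o(1)$, uniformly. In particular $\zeta=o(\delta)$. On $G$, let $y$ be the fraction of members of $\mathcal X$ whose tip is closed, and put
\[
\lambda=\frac{q-y}{pq\,\delta}.
\]
This variable acts as a local slope of $\log N$. We will see that Proposition~\ref{prop:coarse} forces it to be close to one.

\begin{lemma}\label{lem:slope}
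Fix $\lambda_0,s_0>0$ and put $s_1=M\rho^{-8\epsilon}$. Uniformly in $s\in[s_0,s_1]$,
\begin{align}
N(h+s)&\ge e^{(\lambda_0-o(1))s}\,\P(G,\ \lambda\ge\lambda_0),\label{eq:up}\\
N(h-s)&\ge e^{-(\lambda_0+o(1))s}\,\P(G,\ \lambda\le\lambda_0).\label{eq:down}
\end{align}
\end{lemma}
\begin{proof}
Since $\phi$ is independent of $\sam$, we may fix $\sam$ and average over it at the end.

For \eqref{eq:up}, let $i=\lfloor(1-k^{-1/2})s/\delta\rfloor$. Then $i\delta=(1+o(1))s$, and $i\le\zeta|\mathcal X|$ on $G$. Take $\ob$ in $G\cap\{\lambda\ge\lambda_0\}$, and close the tips of $i$ typical members of $\mathcal X$ whose tips are open. There are at least $((1-y-2\zeta)|\mathcal X|)^i/i!$ ways to do this. Each resulting environment has $(q/p)^i$ times the probability of $\ob$. By Lemma~\ref{lem:flip}(2), it satisfies
\[
\phi'\le h+i\delta(1+C/k)\le h+s.
\]
By \eqref{eq:invariant}, the resulting environment determines $\mathcal X$ and $i$, and hence also $y$. It has $y|\mathcal X|+i$ closed tips in $\mathcal X$, so it arises from at most $((y+\zeta)|\mathcal X|)^i/i!$ environments $\ob$. Double counting gives
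\[
N(h+s)\ge\sum_{\ob\in G\cap\{\lambda\ge\lambda_0\}}\P(\{\ob\})\Big(\frac{q(1-y-2\zeta)}{p(y+\zeta)}\Big)^i .
\]
For $\lambda\ge\lambda_0$, the ratio in parentheses is at least
\[
\frac{1+q\lambda_0\delta-C\zeta}{1-p\lambda_0\delta+C\zeta}=e^{(\lambda_0+o(1))\delta}.
\]
This proves \eqref{eq:up}.

For \eqref{eq:down}, let $i=\lceil(1+k^{-1/2})s/\delta\rceil$, and open the tips of $i$ typical members whose tips are closed. Then $\phi'\le h-i\delta(1-C/k)\le h-s$. The same count applies, with the ratio $p(y-2\zeta)/(q(1-y+\zeta))$. For $\lambda\le\lambda_0$ this ratio is at least $e^{-(\lambda_0+o(1))\delta}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ratio}]
Fix $\eta\in(0,1)$. Since $8\epsilon<c_0<1$, we have $s_1\to\infty$, and Proposition~\ref{prop:coarse} gives $N(h\pm s_1)=e^{\pm s_1+o(s_1)}N(h)$. Take $s=s_1$ in Lemma~\ref{lem:slope}, with $\lambda_0=1+\eta$ in \eqref{eq:up} and $\lambda_0=1-\eta$ in \eqref{eq:down}. We obtain
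\[
\P(G,\ |\lambda-1|\ge\eta)\le2e^{-\eta s_1/2}N(h).
\]
By Lemma~\ref{lem:family}, it follows that $\P(G,\ |\lambda-1|<\eta)=(1-o(1))N(h)$.

Now fix $s>0$ and use Lemma~\ref{lem:slope} again, this time with $\lambda_0=1-\eta$ in \eqref{eq:up} and $\lambda_0=1+\eta$ in \eqref{eq:down}. Since $\eta$ is arbitrary, we conclude that
\[
N(h+s)\ge(e^s-o(1))N(h)
\]
for every fixed $s\in\R$, uniformly in $|h|\le M/2$. Applying this to the pairs $(0,s)$ and $(s,-s)$ gives $N(s)/N(0)\to e^s$.
\end{proof}

\end{document}
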